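# Torsion divisors with small critical values, plane trees and periodic square roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a curve of genus $g\ge1$ over a number field of degree $D$, and let $u$ be a function on $C$ with divisor $mP-mQ$. We bound the Faltings height of $C$ by a constant depending only on $g$, times the sum of a power of $D$ and of $1/m$ times the height of the critical values of $u$. If $u$ is a Belyi function, the order of $P-Q$ is therefore bounded by a polynomial in $D$. We deduce that the Galois orbit of a reduced plane tree with a given number of leaves grows at least like a power of the number of edges. We also prove the conjecture of Platonov and Fedorov: up to the natural equivalence, only finitely many square-free polynomials $f$ of given degree over a number field $K$ have a periodic continued fraction for $\sqrt f$ in $K((x))$.

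## §0 Introduction

The uniform boundedness conjecture predicts that the order of a rational torsion point on a Jacobian of dimension $g$ is bounded in terms of $g$ and the degree of the base field. It is a theorem of Merel [Me] for $g=1$. Its analogue over function fields of characteristic zero was recently proved by Looper and Yap [LY]. Over number fields it is open for every $g\ge2$. Several finiteness problems reduce to it, and for this reason they have been solved only in genus one. We consider two of them.

The first comes from dessins d'enfants. Pakovitch [P] attached to a plane tree a hyperelliptic curve with a torsion divisor. When this curve is elliptic, he derived lower bounds for the degree of the field of moduli of the tree.

The second concerns continued fractions in $K((x))$. For a square-free polynomial $f$, the expansion of $\sqrt f$ is very rarely periodic. Platonov and Fedorov determined the cubic polynomials over $\mathbf Q$ for which it is, and conjectured that in every degree there are only finitely many up to equivalence (see [PF1], [PF2]). As far as we know, the later results either stay in genus one or bound in advance the degree of the fundamental $S$-unit, which amounts to bounding the order of the torsion divisor (see [PPZS], [PP]).

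In this paper we settle both problems in every genus. In both, a multiple of the torsion divisor is the divisor of a function whose finite non-zero critical values are roots of unity. We prove uniform boundedness for all divisors of this kind. The main result is Theorem 4.2. For a function $u$ with divisor $mP-mQ$ over a field of degree $D$, it reads
$$h_F(C)\le c(g)\left(\frac{h_{\rm crit}(u)}{m}+D^{4g+1}\right),$$
where $h_{\rm crit}(u)$ is the height of the critical values. It also covers divisors with larger support. The torsion bound is Theorem 5.1. Theorem 6.1 applies it to plane trees and to one-face maps of any genus, and §7 proves the conjecture of Platonov and Fedorov, uniformly over all fields of bounded degree. We do not obtain the full uniform boundedness conjecture, because for a general torsion divisor we have no control on $h_{\rm crit}(u)/m$.

The proof starts from the semi-stable model which separates the zeros and poles of $du/u$. The valuation of $u$ defines an electric current on its intersection graph. Comparing it with the valuation of $du/u$, we show that a place above $p$ contributes to the height, beyond the critical values, only if $p$ divides the numerator of one of the currents. By Kirchhoff's formula, the contribution is then at most logarithmic in the number of singular points of the special fiber. Noether's formula bounds these numbers linearly in the height, and the two estimates together bound the height.

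Several ingredients have precedents. Valuations of a function and of its derivative are compared on such models in [Z1], for polynomials of degree $p$. Proposition 3.1 is a form of the convexity of the discriminant of a cover of a disc ([Lu], [CTT]). For Lamé curves, which have genus one, the divisibility condition at primes of bad reduction appears explicitly in [Z2]. Proposition 4.1 is a slope inequality in the sense of Bost [Bo], close to the Wronskian estimate in [J]. Separating the places according to the size of their special fiber is an idea of Hindry and Silverman [HS].

## §1 Notation and known results

Curves are smooth, projective and geometrically connected. The letters $c$ and $\kappa$ denote positive constants which may change from line to line. Unless otherwise stated they depend only on the integers $g$ and $n$ below.

Let $K$ be a number field of degree $D$. For a place $v$, the absolute value $|\cdot|_v$ extends a standard absolute value of $\mathbf Q$, and $d_v=[K_v:\mathbf Q_v]/D$. A finite place has residue characteristic $p_v$ and residue field of cardinality $Nv$.

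Let $C/K$ be a curve of genus $g\ge1$. We fix $n\ge2$ distinct points $P_i\in C(K)$ and non-zero integers $r_i$ with sum zero, and we set
$$Z=\sum_{i=1}^n r_iP_i,\qquad \rho=\sum_{r_i>0}r_i,\qquad \Lambda=1+\log\rho .$$
Suppose that $u\in K(C)$ has divisor $mZ$ with $m\ge1$, so that $\deg u=m\rho$. The form $du/u$ has $2g-2+n>0$ zeros, counted with multiplicity. If $z_1,\dots,z_k$ are these zeros, we define
$$h_{\rm crit}(u)=h\big(u(z_1)^{-1}:\dots:u(z_k)^{-1}\big)\ge0,$$
where $h$ is the absolute logarithmic Weil height. This number is unchanged when $u$ is multiplied by a constant. It vanishes when the $u(z_j)$ are roots of unity.

After an extension of $K$ of degree bounded in terms of $g$ and $n$, the $z_j$ are rational and the minimal regular model $\mathcal X$ of $C$ is semi-stable (adjoin the $z_j$ and the $15$-torsion of the Jacobian). In this situation, let $\delta_v$ be the number of singular points of the geometric special fiber at $v$. The stable Faltings height is
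$$h_F(C)=-\sum_v d_v\log\|\eta\|_v,\qquad 0\ne\eta\in\det H^0(C,\Omega^1).$$
At a finite place the norm is given by the lattice $\det H^0(\mathcal X,\omega_{\mathcal X})$. At an infinite place it is induced by the hermitian product $\frac i2\int\eta_1\wedge\overline{\eta_2}$. We write $H=\max(1,h_F(C))$.

We use two known inequalities. Noether's formula ([F], [MB]) reads
$$12Dh_F(C)=\omega_{\mathcal X}^2+\sum_v\delta_v\log Nv+\sum_{\sigma:K\to\mathbf C}\delta_{\rm Fal}(C_\sigma)-4gD\log2\pi .$$
One has $\omega_{\mathcal X}^2\ge0$ by [F], and $\delta_{\rm Fal}>-2g\log(2\pi^4)$ by [W]. Hence there is a constant $c_1=c_1(g)\ge1$ such that
$$\sum_v\delta_v\le c_1DH.\tag{1}$$
The second is the torsion bound of Gaudron and Rémond [GR, Théorème 1.2]. It holds without any assumption on the reduction, and gives
$$\#\,{\rm Jac}(C)(K)_{\rm tors}\le c\,(DH)^\kappa\tag{2}$$
with $c$ and $\kappa$ depending only on $g$.

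## §2 The separating model and its graph

In this section and the next, we work over a complete discrete valuation ring $R$ of characteristics $(0,p)$, with algebraically closed residue field and uniformizer $\varpi$. The valuation is normalized by $v(p)=1$. We keep $C$, $Z$ and $u$ as above, over the fraction field of $R$. We assume that the set $S$ of zeros and poles of $du/u$ consists of rational points, and that the minimal regular model $\mathcal X$ is semi-stable. Its intersection graph $G$ has $\delta$ edges and first Betti number at most $g$.

The points of $S$ specialize to smooth points of the special fiber. Whenever two of them have the same specialization, we blow up that point. After finitely many steps we obtain a regular semi-stable model $\mathcal C$ which separates $S$.

Let $\Gamma$ be the intersection graph of $\mathcal C$, with edges of length $v(\varpi)$. For each point of $S$ we add a half-line, called a *leg*, at the component on which the point specializes. Thus $\Gamma$ is obtained from $G$ by attaching trees at vertices. For a vertex $x$ we put
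$$\chi(x)=2g_x-2+{\rm val}(x),$$
where $g_x$ is the geometric genus of the component and ${\rm val}(x)$ counts half-edges and legs.

Let $\varphi(x)$ be the valuation of $u$ along the component $x$. Let $\lambda(x)$ be that of $du/u$, viewed as a rational section of $\omega_{\mathcal C/R}$.

The completed local ring at a singular point of the special fiber is $R[[s,t]]/(st-\varpi)$. At the specialization of a point of $S$ it is $R[[s]]$, with $s$ vanishing at that point. Since $\mathcal C$ separates $S$, in both cases we have
$$u=b\,s^{a}\cdot{\rm unit},\qquad \frac{du}u=b'\,s^{a'}\cdot{\rm unit}\cdot\frac{ds}s,\tag{3}$$
with constants $b,b'$ and integers $a,a'$. We parametrize the corresponding edge or leg by $y=v(s)$, and extend $\varphi$ and $\lambda$ to it by $v(b)+ay$ and $v(b')+a'y$. This defines two continuous functions on $\Gamma$, linear on each edge and each leg.

**2.1 Lemma.** *The following hold.*

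1. *We have $\chi(x)\ge0$ for every vertex, and $\chi(x)\ge1$ if $x$ carries a leg.*
2. *At a vertex $x$, the outgoing slopes of $\varphi$ have sum $0$, and those of $\lambda$ have sum $\chi(x)$.*
3. *On an edge or leg where $\varphi$ has slope $a\ne0$, we have $\lambda\le v(a)$.*
4. *On the leg of $P_i$, the slope of $\varphi$ is $mr_i$ and $\lambda$ is constant, equal to $v(mr_i)$. On the leg of a zero $z$ of $du/u$, the function $\varphi$ is constant, equal to $v(u(z))$.*

*Proof.* Since $\mathcal X$ is minimal and $g\ge1$, a rational component of $\mathcal X$ has at least two half-edges in $G$. This gives (1) for the vertices of $G$. Any other component meets the component from which it was blown up, and receives at least two points of $S$ when it is created. So its valence is at least $2$, and at least $3$ if one of these points stays on it.

For (2), divide $u$ and $du/u$ by constants of valuations $\varphi(x)$ and $\lambda(x)$. Their reductions are a non-zero function and a non-zero differential on the normalization of $x$. These have no zeros or poles outside the points corresponding to half-edges and legs. At those points, by (3), their orders are the outgoing slope of $\varphi$ and the outgoing slope of $\lambda$ minus one. The two divisors have degrees $0$ and $2g_x-2$, which proves (2).

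For (3), expand $du/u=\left(\sum_jc_js^j\right)ds/s$ on the annulus or punctured disc under consideration. The residue $c_0$ equals $a$, and $\lambda(y)=\min_j(v(c_j)+jy)\le v(c_0)$.

Finally, (4) is read from (3). At $P_i$ we have $a=mr_i$ and $a'=0$, and the residue is $mr_i$. At a zero of $du/u$ we have $a=0$. ∎

We call *currents* the non-zero slopes of $\varphi$ divided by $m$, and we set
$$w=\max\{v(I)\mid I\text{ is a current}\},\qquad t_0=\max_j v(u(z_j)).$$
The integers $r_i$ are currents, so $w\ge0$.

## §3 Two local estimates

**3.1 Proposition.** *Every vertex $x$ carrying a leg satisfies $\varphi(x)\le t_0+w\deg u$.*

*Proof.* Let $t>t_0$ be different from the values of $\varphi$ at the vertices. The set $E(t)=\varphi^{-1}(t)$ is finite. For $y\in E(t)$, let $a(y)>0$ be the absolute value of the slope of $\varphi$ at $y$, and define
$$\Delta(t)=\sum_{y\in E(t)}a(y)\lambda(y).$$
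By Lemma 2.1(2), the total ascending slope of $\varphi$ at a vertex equals its total descending slope. Hence $\Delta$ extends to a continuous, piecewise linear function on $(t_0,\infty)$. For the same reason $\sum_{y\in E(t)}a(y)$ does not depend on $t$. For large $t$, the set $E(t)$ has one point on each leg with $r_i>0$, and no other point. Therefore
$$\sum_{y\in E(t)}a(y)=\deg u,\qquad \Delta(\infty)=\sum_{r_i>0}mr_i\,v(mr_i).$$

A point $y$ of $E(t)$ moves with speed $1/a(y)$ as $t$ varies. So $\Delta'(t)$ is the sum over $E(t)$ of the slopes of $\lambda$, taken in the direction in which $\varphi$ increases.

Now add the relations of Lemma 2.1(2) for $\lambda$ over all vertices with $\varphi>t$. An edge joining two such vertices contributes zero. Since $t>t_0$, none of these vertices carries the leg of a zero of $du/u$, and $\lambda$ is constant on the other legs. Only the edges meeting $E(t)$ remain, and we find
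$$\Delta'(t)=-\sum_{\varphi(x)>t}\chi(x).$$
We integrate from $t_0$ to $\infty$ and apply Lemma 2.1(3). For $t$ slightly larger than $t_0$, this gives
$$\sum_x\chi(x)\max\big(0,\varphi(x)-t_0\big)\le\sum_{y\in E(t)}a(y)\,v(a(y))-\sum_{r_i>0}mr_i\,v(mr_i).\tag{4}$$
The first sum on the right is at most $(v(m)+w)\deg u$, and the second is at least $v(m)\deg u$. We conclude with Lemma 2.1(1). ∎

The terms in $v(m)$ have cancelled, so the primes dividing $m$ play no special role. The next bound is also independent of $m$.

**3.2 Proposition.** *There is a non-zero integer $N=\sum_i c_ir_i$, with $c_i\in\mathbf Z$ and $|c_i|\le\max(1,\delta)^g$, such that $w\le v(N)$.*

*Proof.* Consider first a leg, or an edge of one of the trees attached to $G$. By Lemma 2.1(2) and (4), its current is, up to sign, the sum of the $r_i$ over the legs lying beyond it. It therefore has the required form.

Let $x_i$ be the vertex of $G$ on which $P_i$ specializes in $\mathcal X$. The slopes of $\varphi/m$ on $G$ satisfy Kirchhoff's laws for the network $G$ with equal resistances and with sources $r_i$ at the $x_i$. They are thus equal to $\sum_ir_iJ_i$, where $J_i$ is the unit current between $x_i$ and $x_1$.

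Let $\tau$ be the number of spanning trees of $G$. By Kirchhoff's theorem [B, Chapter II], the value of $\tau J_i$ on an edge is the difference of the cardinalities of two sets of spanning trees. It is therefore an integer of absolute value at most $\tau$. A spanning tree is determined by the edges it omits, and there are at most $g$ of them, so $\tau\le\max(1,\delta)^g$. Every current on $G$ is thus equal to $N/\tau$ with $N$ as in the statement, and $v(N/\tau)\le v(N)$. ∎

## §4 The height of the curve

We return to the number field $K$, enlarged as in §1. For a finite place $v$, let $w_v$ be the number $w$ computed over the completed maximal unramified extension of $K_v$. By Proposition 3.2, it vanishes for almost all $v$. We put
$$\mathcal W=\sum_{v\text{ finite}}d_v\,w_v\log p_v .$$

**4.1 Proposition.** *We have*
$$h_F(C)\le\frac g2\log g+2ng^2\left(\frac{h_{\rm crit}(u)}{\deg u}+\mathcal W\right).$$

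*Proof.* Let $P$ be a zero of $u$ of maximal order $e$, so that $e\ge(\deg u)/n$. Let $a_1<\dots<a_g\le2g-1$ be the Weierstrass gaps at $P$. The orders at $P$ of the holomorphic forms are then the $a_j-1$. Put $W=\sum a_j\le2g^2$.

Given a local parameter $s$ at $P$, let ${\rm lc}_s(u)$ be the coefficient of $s^e$ in $u$. For $\eta=\eta_1\wedge\dots\wedge\eta_g$, let ${\rm Wr}_s(\eta)$ be the determinant of the coefficients of $s^{a_j-1}ds$ in the $\eta_i$. On a basis with orders $a_j-1$, it is the product of the leading coefficients. It follows that ${\rm Wr}_s$ is a non-zero linear form on $\det H^0(C,\Omega^1)$.

A substitution $s=\alpha s'+\cdots$ multiplies ${\rm Wr}_s$ by $\alpha^W$ and ${\rm lc}_s(u)$ by $\alpha^e$. Hence, for a fixed non-zero $K$-rational $\eta$, the number
$$\Theta={\rm Wr}_s(\eta)^e\,{\rm lc}_s(u)^{-W}$$
belongs to $K^*$ and does not depend on $s$. We estimate it with a different parameter at each place. Set $\varrho_v=\min_j|u(z_j)|_v$.

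*a) Finite places.* Take the parameter $s$ of (3) on the leg of $P$, and let $x$ be the vertex carrying this leg. The residue disc of $P$ in $\mathcal C$ is contained in its residue disc in $\mathcal X$. So the sections of $\omega_{\mathcal X}$ belong to $R[[s]]\,ds$, and $|{\rm Wr}_s(\eta)|_v\le\|\eta\|_v$. Moreover ${\rm lc}_s(u)$ has valuation $\varphi(x)$. Since $t_0\log p_v=-\log\varrho_v$, Proposition 3.1 gives
$$\log|\Theta|_v\le e\log\|\eta\|_v-W\log\varrho_v+W(\deg u)\,w_v\log p_v .$$

*b) Infinite places.* The function $u$ is unramified above $0<|u|<\varrho_v$. The component of $\{|u|<\varrho_v\}$ containing $P$ is therefore a disc $|s|<1$, on which $u=\varrho_vs^e$. A holomorphic form $\sum_{j\ge1}b_js^{j-1}ds$ of norm one satisfies $\sum_j\pi|b_j|^2/j\le1$, as one sees by integrating over this disc. Hence $|b_j|^2\le g$ for $j\le2g-1$. Using an orthonormal basis with orders $a_j-1$, we get $|{\rm Wr}_s(\eta)|_v\le g^{g/2}\|\eta\|_v$. Thus
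$$\log|\Theta|_v\le e\log\|\eta\|_v-W\log\varrho_v+\frac{eg}2\log g .$$

We multiply these inequalities by $d_v$ and add them. Since $-\sum_vd_v\log\varrho_v=h_{\rm crit}(u)$, the product formula yields
$$e\,h_F(C)\le\frac{eg}2\log g+W\,h_{\rm crit}(u)+W(\deg u)\,\mathcal W .$$
It remains to divide by $e$. ∎

**4.2 Theorem.** *Let $C$ be a curve of genus $g\ge1$ over a number field $K$ of degree $D$. Let $u\in K(C)$ have divisor $mZ$, where $Z=\sum_{i=1}^nr_iP_i$ is supported on $n$ rational points. With $\Lambda=1+\log\sum_{r_i>0}r_i$, we have*
$$h_F(C)\le c(g,n)\left(\frac{h_{\rm crit}(u)}{\deg u}+(D\Lambda)^{2gn+1}\right).$$

*Proof.* Enlarging $K$ as in §1 multiplies $D$ by a bounded factor, so we may do it. Let $Y\ge1$ be a real number. We split $\mathcal W$ into two parts.

For a place with $\delta_v\le Y$, Proposition 3.2 bounds $w_v$ by the valuation of an element of the set $\mathcal N$ of non-zero integers $\sum c_ir_i$ with $|c_i|\le Y^g$. This set has at most $(3Y^g)^n$ elements, each of absolute value at most $2\rho Y^g$. Since $\sum_{v\mid p}d_v=1$ for every prime $p$, these places contribute at most
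$$\sum_{N\in\mathcal N}\sum_pv_p(N)\log p=\sum_{N\in\mathcal N}\log|N|\le(3Y^g)^n\log(2\rho Y^g).$$

For a place with $\delta_v>Y$, the same proposition gives
$$w_v\log p_v\le\log(2\rho\,\delta_v^g)\le(g+1)\Lambda\sqrt{\delta_v}\le(g+1)\Lambda\,\frac{\delta_v}{\sqrt Y}.$$
By (1), and since $d_v\le1$, these places contribute at most $(g+1)c_1D\Lambda H/\sqrt Y$.

Choose $\sqrt Y=4ng^2(g+1)c_1D\Lambda$. Proposition 4.1 then gives
$$H\le1+\frac g2\log g+2ng^2\,\frac{h_{\rm crit}(u)}{\deg u}+2ng^2(3Y^g)^n\log(2\rho Y^g)+\frac H2 .$$
We have $Y^{gn}=c\,(D\Lambda)^{2gn}$ and $\log(2\rho Y^g)\le c\,D\Lambda$. The theorem follows. ∎

**4.3 Corollary.** *Under the same hypotheses, the order of $Z$ in the Jacobian of $C$ is at most*
$$c\left(D\Lambda\left(1+\frac{h_{\rm crit}(u)}{\deg u}\right)\right)^\kappa .$$

*Proof.* Combine the theorem with (2). ∎

## §5 Differentials with rational periods

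We now view $K$ as a subfield of $\mathbf C$. Let $\omega$ be a meromorphic differential on $C(\mathbf C)$ whose only poles are simple poles at the $P_i$, with residues $r_i$. Its *relative periods* are its integrals along the paths which avoid the poles and join two zeros of $\omega$, possibly equal.

**5.1 Theorem.** *Suppose that $g\ge1$, that $C$ and the $P_i$ are defined over a number field $K$ of degree $D$, and that all the relative periods of $\omega$ lie in $2\pi i\,\mathbf Q$. Let $N$ be the least positive integer such that those of $N\omega$ lie in $2\pi i\,\mathbf Z$. Then $N\le c\,(D\Lambda)^\kappa$, where $c$ and $\kappa$ depend only on $g$ and $n$.*

*Proof.* Let $m$ be the least positive integer such that the integrals of $m\omega$ along closed paths lie in $2\pi i\,\mathbf Z$. Fix a zero $z_1$ of $\omega$ and set $u=\exp\left(m\int_{z_1}\omega\right)$. This is a rational function with divisor $mZ$.

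The order $m'$ of $Z$ divides $m$. If $m'Z$ is the divisor of $u'$, then $m'\omega=du'/u'$, so $m'=m$ by minimality.

The divisor $mZ$ is defined over $K$, so $u$ is a constant multiple of an element of $K(C)$. Hence $\omega$ is defined over $K$, and its zeros $z_j$ are rational over an extension $K'$ of bounded degree. Since $u(z_1)=1$, we have $u\in K'(C)$.

By hypothesis, the $u(z_j)$ are roots of unity. Thus $h_{\rm crit}(u)=0$, and Corollary 4.3 gives $m\le c\,(D\Lambda)^\kappa$. Let $q$ be the order of the group generated by the $u(z_j)$. Then $N=mq$. Since $K'$ contains the $q$-th roots of unity, $q\le2[K':\mathbf Q]^2$. ∎

Recall that a *Belyi function* is a non-constant function unramified outside the fibers above $0$, $1$ and $\infty$.

**5.2 Corollary.** *Let $u$ be a Belyi function with a single zero $P$ and a single pole $Q$, on a curve of genus $g\ge1$. Suppose that the curve and $u$ are defined over a number field of degree at most $D$. Then $P-Q$ has order at most $c\,D^\kappa$, where $c$ and $\kappa$ depend only on $g$. For given $g$ and $D$, only finitely many triples $(C,P,Q)$ occur, up to isomorphism over $\mathbf C$.*

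*Proof.* The points $P$ and $Q$ are rational. Apply the theorem to $\omega=du/(u\deg u)$. The function $\exp\left(N\int_{z_1}\omega\right)$ is a Belyi function with divisor $NP-NQ$. Its degree $N$ is bounded, and there are finitely many Belyi functions of a given degree up to isomorphism. ∎

## §6 Plane trees and one-face maps

A *one-face map* of genus $\gamma$ is a connected graph, with at least one edge, embedded in a closed oriented surface of genus $\gamma$ so that its complement is a disc. For $\gamma=0$ these are the plane trees. A *leaf* is a vertex of valence one. A *chain* is a maximal path whose interior vertices have valence two. The map is *reduced* if the lengths of its chains have greatest common divisor $1$. Every one-face map is obtained from a unique reduced one by dividing all the edges into the same number $k$ of parts.

A one-face map with $m$ edges corresponds to a curve $X$ of genus $\gamma$ and a function $A$ of degree $2m$ on $X$. This function has a single pole and is unramified outside the fibers above $\pm1$ and $\infty$. The graph is $A^{-1}([-1,1])$. The vertices form the fiber above $1$, with ramification indices equal to the valences. The midpoints of the edges form the fiber above $-1$, with ramification index $2$.

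The absolute Galois group of $\mathbf Q$ acts on these pairs $(X,A)$. A Belyi function with a marked point above $\infty$ can be defined over its field of moduli ([Bi], [SV]). Since the pole is unique, a map whose Galois orbit has $D$ elements is therefore defined over a field of degree $D$.

Dividing the edges into $k$ parts replaces $A$ by $T_k\circ A$, where $T_k$ is the Chebyshev polynomial. This operation is injective on isomorphism classes and commutes with the Galois action. So it preserves the size of the orbit, and we may restrict to reduced maps.

**6.1 Theorem.** *Consider a reduced one-face map of genus $\gamma$, with $l$ leaves and $m$ edges, whose Galois orbit has $D$ elements. Then $m\le c\,D^\kappa$, where $c$ and $\kappa$ depend only on $\gamma$ and $l$.*

*Proof.* A reduced path has one edge, so we may assume that the map is not a path. Every chain then has an end of valence at least $3$. Euler's formula gives $\sum_x({\rm val}(x)-2)=4\gamma-2$. Hence the number $o$ of vertices of odd valence is at most $4\gamma-2+2l$.

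Let $(X,A)$ be a model over a field $K$ of degree $D$. As in [P], consider the cover $C\to X$ defined by
$$u+u^{-1}=2A .$$
The function $u$ has zeros and poles only above the pole of $A$, so it cannot be a function on $X$. The cover is therefore geometrically connected of degree two. It is obtained by adjoining $\sqrt{A^2-1}$, so it is ramified exactly at the vertices of odd valence. The genus of $C$ is $g=2\gamma-1+o/2$. It is bounded in terms of $\gamma$ and $l$, and it is at least $1$, because $o\ge3$ when $\gamma=0$.

The function $u$ has a single zero and a single pole. Both have order $2m$ and are rational over $K$. The differential
$$\omega=\frac{du}{2m\,u}=\frac{dA}{2m\sqrt{A^2-1}}$$
has residues $\pm1$. A local computation shows that its zeros are the points above the vertices of valence at least $3$. At these points $u=1$, so Theorem 5.1 applies, with $n=2$ and $\rho=1$. It provides an integer $N\le c\,D^\kappa$.

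Lift a chain of length $a$ to a path in $C$. Along this path $u=e^{i\theta}$, and $\omega=i\,d\theta/2m$ does not vanish in its interior. So $\theta$ is monotonic and varies by $2\pi$ on each edge. The integral of $\omega$ along the path is therefore $\pm\pi ia/m$.

If both ends of the chain have valence at least $3$, this integral is a relative period. Otherwise one end is a leaf, which is a branch point of $C\to X$. Going to the leaf along one lift and returning along the other then gives the relative period $\pm2\pi ia/m$, because the involution of $C$ changes the sign of $\omega$.

In both cases $m$ divides $Na$. The map is reduced, so $m$ divides $N$. ∎

A pointed Riemann surface $(X,P)$ of genus $\gamma\ge1$ carries a Strebel differential with a double pole at $P$ and no other pole. It is unique once its leading coefficient at $P$ is fixed [St]. Its critical graph is a metric graph with one face. When the lengths of the edges are commensurable, $(X,P)$ is defined over $\overline{\mathbf Q}$ [MP].

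**6.2 Corollary.** *Fix $\gamma\ge1$ and $D$. Up to isomorphism over $\mathbf C$, only finitely many pointed curves of genus $\gamma$, defined over number fields of degree at most $D$, have a Strebel graph with commensurable edge lengths.*

*Proof.* Let $(X,P)$ be such a curve, defined over $K$. Rescale the lengths to coprime integers and cut the edges into segments of length one. This gives a reduced one-face map without leaves. Its function $A$ lives on $X$ and has its pole at $P$. The Strebel differential is a constant multiple of $dA^2/(A^2-1)$, as in [MP].

A conjugate $A^\sigma$ over $K$ is a function on the same curve, with the same pole and the same ramification indices. It therefore defines a Strebel differential with the same leading coefficient. By uniqueness the two differentials coincide, and so do the two maps. The Galois orbit of the map thus has at most $D$ elements, and Theorem 6.1 bounds its number of edges. ∎

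## §7 Periodic square roots

Let $f\in K[x]$ be square-free of degree $d\ge1$, and suppose that $f(0)$ is a non-zero square in $K$. Then $\alpha_0=\sqrt f$ belongs to $K((x))$. Put $X=1/x$. For a Laurent series $\alpha$ in $x$, let $[\alpha]\in K[X]$ be the sum of its terms of non-positive degree. The continued fraction of $\sqrt f$ is defined by
$$a_i=[\alpha_i],\qquad\alpha_{i+1}=(\alpha_i-a_i)^{-1}.$$
We say that $\sqrt f$ is *periodic* if the sequence $(a_i)$ is eventually periodic. The polynomial $F(X)=X^df(1/X)$ is square-free of degree $d$, and $F(0)\ne0$.

**7.1 Lemma.** *If $\sqrt f$ is periodic, there is a polynomial $A\in K[X]$ with critical values in $\{\pm1\}$ such that the roots of $A^2-1$ are the following: the point $0$, with multiplicity $d$; the roots of $F$, with multiplicity $1$; and possibly other points, with multiplicity $2$.*

*Proof.* We have $\alpha_{i+t}=\alpha_i$ for some $i\ge1$ and some even $t\ge2$. The product of the matrices $\left(\begin{smallmatrix}a_j&1\\1&0\end{smallmatrix}\right)$ for $i\le j<i+t$ fixes $\alpha_i$. It has determinant $1$, and it is not scalar because $\deg a_j\ge1$. Conjugating it in ${\rm GL}_2(K[X])$, we obtain a non-scalar matrix of ${\rm SL}_2(K[X])$ which fixes $\alpha_0$.

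Now $\alpha_0\notin K(X)$ and $X^d\alpha_0^2=F$, with $X^d$ and $F$ coprime. The matrix must therefore have the form $\left(\begin{smallmatrix}A&FB\\X^dB&A\end{smallmatrix}\right)$ with $B\ne0$, and
$$A^2-X^dFB^2=1 .$$
In particular $\deg A=d+\deg B$. Differentiating, we see that $X^{d-1}B$ divides $AA'$. It is prime to $A$ and has the same degree as $A'$. Hence $A'$ is a constant multiple of $X^{d-1}B$, and the critical values of $A$ lie in $\{\pm1\}$.

At a root of $A^2-1$ of multiplicity $e$, the derivative $A'$ vanishes to order $e-1$. If the root is non-zero, this gives $e={\rm ord}\,F+2(e-1)$, that is $e=2-{\rm ord}\,F$. At the origin it gives $e=d+2\,{\rm ord}\,B$ and $e=d+{\rm ord}\,B$, so $e=d$. ∎

**7.2 Theorem.** *Fix $d\ge1$. Consider the square-free polynomials $f$ of degree $d$, over all number fields of degree at most $D$, for which $\sqrt f$ is periodic. Up to the substitutions $f(x)\mapsto af(bx)$ with $a,b\in\overline{\mathbf Q}^{\,*}$, there are at most $c\,D^\kappa$ of them, where $c$ and $\kappa$ depend only on $d$.*

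*Proof.* The set $A^{-1}([-1,1])$, with vertices $A^{-1}(\pm1)$, is a plane tree. In the notation of §6, its function is $2A^2-1$. This function is defined over $K$, so the Galois orbit of the tree has at most $D$ elements.

Suppose that $d\ge3$. By Lemma 7.1, the tree consists of $d$ chains issuing from the vertex $0$, and its leaves are the roots of $F$. Passing to the associated reduced tree changes neither the size of the orbit nor the positions of the center and the leaves. The reduced tree therefore determines $F$, up to a constant factor and a dilation of $X$. By Theorem 6.1 it has at most $c\,D^\kappa$ edges. It is determined by the lengths of its $d$ chains in cyclic order, so there are at most $(c\,D^\kappa)^d$ possibilities.

For $d=1$ there is a single class. For $d=2$ the tree is a path, so $A=\pm T_m(aX+b)$, and $F$ is proportional to $(aX+b)^2-1$. The class of $f$ is determined by $b^2$. This number belongs to $K$, since it equals $(e_1+e_2)^2/(e_1-e_2)^2$, where $e_1,e_2$ are the roots of $F$. The origin is a vertex, so $b=\cos(\pi j/m)$ for some $j$. Thus $2b^2-1$ is the real part of a root of unity of degree at most $2D$. The order of this root of unity is at most $8D^2$, which leaves at most $64D^4$ possibilities. ∎

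Over a fixed field $K$, one uses the equivalence relation generated by
$$f(x)\sim a^2f(bx^k),\qquad a,b\in K^*,\quad k\ge1 .$$
The following statement is the conjecture of Platonov and Fedorov.

**7.3 Corollary.** *For every number field $K$ and every $d$, there are only finitely many equivalence classes of square-free polynomials $f\in K[x]$ of degree at most $d$ such that $\sqrt f$ is periodic in $K((x))$.*

*Proof.* We may assume that $f(0)=1$. Write $f(x)=f_0(x^k)$, where the exponents occurring in $f_0$ have greatest common divisor $1$. The polynomial $f_0$ is square-free. The continued fraction of $\sqrt f$ is obtained from that of $\sqrt{f_0}$ by substituting $x^k$ for $x$, so $\sqrt{f_0}$ is periodic.

Suppose that two such polynomials satisfy $f_1(x)=af_0(bx)$ over $\overline{\mathbf Q}$. Then $a=1$, and $b^j\in K$ for every exponent $j$ occurring in $f_0$. Hence $b\in K$. Each class of Theorem 7.2 thus gives at most one class over $K$. ∎

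## §8 An example

For $d\ge3$, the polynomial
$$A=1+2X^d(dX-d-1)$$
has critical points $0$ and $1$, with critical values $1$ and $-1$. Its tree has $d$ chains, of lengths $2,1,\dots,1$. It is reduced, it has $d+1$ edges, and it is defined over $\mathbf Q$. The bound of Theorem 6.1 must therefore depend on the number of leaves.

For $d=3$ we find
$$A^2-1=4X^3(X-1)^2F,\qquad F=(3X-4)(3X^2+2X+1).$$
The corresponding polynomial $f=9-6x-5x^2-4x^3$ is equivalent to $1+2x-5x^2+12x^3$, one of the cubics found in [PF1].

We test the local estimate on the curve $y^2=XF(X)$ with $u=A+2X(X-1)y$. The function $u$ has a zero $P$ and a pole $Q$, both of order $4$, at the two points at infinity. The form $du/u=12X\,dX/y$ vanishes only at the point $X=0$, where $u=1$. Hence $t_0=0$ at every place.

Take $p=3$ and $\xi=3X$. The equation becomes
$$(3y)^2=\xi(\xi-4)(\xi^2+2\xi+3)\equiv\xi^2(\xi-1)^2\pmod 3 .$$
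The two roots near $0$ differ by an element of valuation $1$, and the two roots near $1$ by an element of valuation $3$. So $G$ is a cycle with $8$ edges. The vertices carrying $P$ and $Q$ cut it into arcs of lengths $2$ and $6$, and the zero of $du/u$ specializes at the middle of the short arc.

The slopes of $\varphi$ on the two arcs are $3$ and $1$, and $\varphi=3$ at the vertex carrying $P$. The left side of (4) is therefore $3$. Its right side is
$$3\,v(3)+1\cdot v(1)-4\,v(4)=3 .$$
Thus (4) is an equality here, and the prime $3$ contributes to $\mathcal W$ through the current $3/4$.

## References

[B] B. Bollobás, *Modern graph theory*, Graduate Texts in Math. 184, Springer, 1998.

[Bi] B. Birch, *Noncongruence subgroups, covers and drawings*, in The Grothendieck theory of dessins d'enfants, LMS Lecture Notes 200 (1994), 25–46.

[Bo] J.-B. Bost, *Périodes et isogénies des variétés abéliennes sur les corps de nombres*, Séminaire Bourbaki, Astérisque 237 (1996).

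[CTT] A. Cohen, M. Temkin, D. Trushin, *Morphisms of Berkovich curves and the different function*, Adv. Math. 303 (2016).

[F] G. Faltings, *Calculus on arithmetic surfaces*, Ann. of Math. 119 (1984).

[GR] É. Gaudron, G. Rémond, *Polarisations et isogénies*, Duke Math. J. 163 (2014).

[HS] M. Hindry, J. Silverman, *The canonical height and integral points on elliptic curves*, Invent. Math. 93 (1988).

[J] A. Javanpeykar, *Polynomial bounds for Arakelov invariants of Belyi curves*, Algebra Number Theory 8 (2014).

[Lu] W. Lütkebohmert, *Riemann's existence problem for a $p$-adic field*, Invent. Math. 111 (1993).

[LY] N. Looper, J. W. Yap, *Uniform boundedness of small points on abelian varieties over function fields*, arXiv:2603.23396.

[MB] L. Moret-Bailly, *La formule de Noether pour les surfaces arithmétiques*, Invent. Math. 98 (1989).

[Me] L. Merel, *Bornes pour la torsion des courbes elliptiques sur les corps de nombres*, Invent. Math. 124 (1996).

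[MP] M. Mulase, M. Penkava, *Ribbon graphs, quadratic differentials on Riemann surfaces, and algebraic curves defined over $\overline{\mathbf Q}$*, Asian J. Math. 2 (1998).

[P] F. Pakovitch, *Combinatoire des arbres planaires et arithmétique des courbes hyperelliptiques*, Ann. Inst. Fourier 48 (1998), 323–351.

[PF1] V. P. Platonov, G. V. Fedorov, *On the problem of periodicity of continued fractions in hyperelliptic fields*, Sb. Math. 209 (2018), 519–559.

[PF2] V. P. Platonov, G. V. Fedorov, *On the problem of classification of periodic continued fractions in hyperelliptic fields*, Russian Math. Surveys 75 (2020), 785–787.

[PP] V. P. Platonov, M. M. Petrunin, *New results on the periodicity problem for continued fractions of elements of hyperelliptic fields*, Trudy Mat. Inst. Steklova 320 (2023), 278–286.

[PPZS] V. P. Platonov, M. M. Petrunin, V. S. Zhgoon, Yu. N. Shteinikov, *On the finiteness of hyperelliptic fields with special properties and periodic expansion of $\sqrt f$*, Dokl. Math. 98 (2018).

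[St] K. Strebel, *Quadratic differentials*, Springer, 1984.

[SV] J. Sijsling, J. Voight, *On explicit descent of marked curves and maps*, Res. Number Theory 2 (2016).

[W] R. Wilms, *New explicit formulas for Faltings' delta-invariant*, Invent. Math. 209 (2017).

[Z1] L. Zapponi, *Specialization of polynomial covers of prime degree*, Pacific J. Math. 214 (2004).

[Z2] L. Zapponi, *Lamé curves with bad reduction*, arXiv:math/0611429.
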